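# The sharp exponent in Dvoretzky's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N(k,\varepsilon)$ be the least $n$ such that every $n$-dimensional real normed space has a $k$-dimensional subspace within Banach–Mazur distance $1+\varepsilon$ of Euclidean space. We prove that, for all $k\ge3$ and $\varepsilon>0$,
$$\lambda^{(k-1)/2}\le N(k,\varepsilon)\le 3k^2\log(4k\lambda)\,\lambda^{(k-1)/2},\qquad \lambda=\frac{(1+\varepsilon)^2}{\varepsilon(2+\varepsilon)}.$$
So the optimal exponent of $1/\varepsilon$ is $(k-1)/2$, as Milman conjectured. The estimate also determines the leading constant in Dvoretzky's theorem for every fixed $\varepsilon$. We obtain sharp exponents for round sections of non-symmetric bodies, for simultaneous sections, and for complex spaces as well.

## 1. Introduction

### Previous results

Dvoretzky [D] proved that $N(k,\varepsilon)$ is finite, and Milman [M1] proved that $N(k,\varepsilon)\le e^{C(\varepsilon)k}$. Work of Gordon [G], Schechtman [S], and Paouris and Valettas [PV] reduced $C(\varepsilon)$ to $C\varepsilon^{-1}\log(1/\varepsilon)$ for small $\varepsilon$.

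The cube shows that $N(k,\varepsilon)\ge c_k\varepsilon^{-(k-1)/2}$. Milman conjectured that this is the true order (see [M2, GM]). For $k=2$ this follows from an argument of Gromov presented in [M2]. Bourgain and Lindenstrauss [BL] obtained the bound $C_k\varepsilon^{-(k-1)/2}\log(1/\varepsilon)$ for spaces with a 1-symmetric basis.

The first polynomial bound for general spaces is due to Klartag and Moshe [KM]. They proved that if
$$n\ge (C/\varepsilon)^{k/2+1},$$
then every convex body in $\mathbb R^n$ has an $\varepsilon$-round $k$-dimensional section through any given interior point. They also proved a simultaneous version for several bodies. Their abstract mentions a sharper dependence on $\varepsilon$ without specifying it. I have not consulted their full text, so my comparison is with the displayed bound.

### New results

Throughout, $\alpha\in(0,\pi/2)$ and $\lambda>1$ are defined by
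$$\cos\alpha=\frac1{1+\varepsilon},\qquad \lambda=\frac1{\sin^2\alpha}=\frac{(1+\varepsilon)^2}{\varepsilon(2+\varepsilon)}.$$
We have $\lambda\ge1/(2\varepsilon)$, and $\lambda\sim1/(2\varepsilon)$ as $\varepsilon\to0$.

**Theorem 1.** For all $k\ge3$ and $\varepsilon>0$,
$$\lambda^{(k-1)/2}\le N(k,\varepsilon)\le 3k^2\log(4k\lambda)\,\lambda^{(k-1)/2}.$$

The lower bound is the classical one from the cube. The upper bound is new. Two consequences are immediate.

**Corollary 2.**

(a) For each $k\ge3$,
$$\lim_{\varepsilon\to0}\frac{\log N(k,\varepsilon)}{\log(1/\varepsilon)}=\frac{k-1}2 .$$

(b) Fix $\varepsilon>0$. The largest $k$ such that every $n$-dimensional real normed space has a $(1+\varepsilon)$-Euclidean subspace of dimension $k$ is
$$\frac{2\log n}{\log\lambda}+O_\varepsilon(\log\log n).$$

This settles the exponent in Milman's conjecture. It does not settle the strongest form of the conjecture, because one factor $\log(1/\varepsilon)$ remains between the bounds for fixed $k$.

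A *body* will mean a compact convex set with $0$ in its interior. It need not be symmetric. We write $B^n$ for the Euclidean unit ball.

**Theorem 3.** There is an absolute constant $C$ with the following property. Let $k\ge3$, $0<\varepsilon\le1/2$, and let $K_1,\dots,K_m\subset\mathbb R^n$ be bodies. If
$$n\ge m\,(C/\varepsilon)^{(k-1)/2}\log(m/\varepsilon),$$
then there are a $k$-dimensional linear subspace $E$ and radii $\rho_j>0$ such that
$$\rho_j(B^n\cap E)\subset K_j\cap E\subset(1+\varepsilon)\rho_j(B^n\cap E)\qquad(1\le j\le m).$$
Conversely, if this conclusion holds for all $m$-tuples of bodies in $\mathbb R^n$, then $n\ge\frac49\,m\,(2\varepsilon)^{-(k-1)/2}$.

Define $N_{\mathbb C}(k,\varepsilon)$ like $N(k,\varepsilon)$, using complex spaces, complex-linear maps and complex dimensions.

**Theorem 4.** For all $k\ge2$ and $\varepsilon>0$,
$$\lambda^{k-1}\le N_{\mathbb C}(k,\varepsilon)\le5\log(8\lambda)\,(16\lambda)^{k-1}.$$

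### The method and its sources

Let $K\subset\mathbb R^n$ be a body, with polar $K^\circ$ and gauge $\|x\|_K=\max_{u\in K^\circ}\langle u,x\rangle$. Put
$$\mathcal O_k(K)=\{A\in\mathbb R^{n\times k}:A(B^k)\subset K\}=\{A:|A^Tu|\le1\text{ for all }u\in K^\circ\}.$$
This is a symmetric convex body in $\mathbb R^{n\times k}$. Our main tool extends Archimedes' theorem on the sphere and the cylinder.

**Theorem 5.** For every body $K$ and every $k\ge3$ there is a random matrix $A\in\mathcal O_k(K)$ such that

1. $AQ$ has the same law as $A$ for every $Q\in O(k)$;
2. the first $k-2$ columns of $A$ form a uniformly distributed point of $\mathcal O_{k-2}(K)$.

A uniform point of $\mathcal O_k(K)$ cannot give an exponent below $(k+1)/2$ (see the remark in Section 5). Theorem 5 supplies two further dimensions at no cost.

The proof uses the main idea of Kamiya, Takemura and Kuriki [KTK]. For a measure that is relatively invariant under dilations, "length" and "direction" are independent for *any* star-shaped cross section, and the law of the length does not depend on that cross section. We apply this to a complex Monge–Ampère density while deforming the cross section.

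The resulting identity, Lemma 6, is a form of the classical fact that $\log^+\max_i|\ell_i|$ has normalized Monge–Ampère mass one. It is a counterpart, with the inequalities reversed, of the invariance lemma for branched polymers [KW, MP]. Combining such a lemma with Archimedes' theorem is the mechanism of dimensional reduction for polymers [BI, KW, H]. The case $k=3$ of Theorem 5 is related to the positive measure on 3-planes with which Lin, Liu and Xiong [LLX] solved the lower-dimensional Busemann–Petty problem. Changing the probabilistic model in Dvoretzky's theorem is also the strategy of [KM].

Apart from textbook facts, we use one external theorem.

**Rogers–Brascamp–Lieb–Luttinger inequality** [R, BLL]. Let $f_1,\dots,f_L\ge0$ be measurable functions on $\mathbb R^d$ with symmetric decreasing rearrangements $f_i^*$, and let $u_{il}$ be real numbers. Then
$$\int_{(\mathbb R^d)^n}\prod_{i=1}^Lf_i\Big(\sum_{l=1}^nu_{il}x_l\Big)\,dx\le\int_{(\mathbb R^d)^n}\prod_{i=1}^Lf_i^*\Big(\sum_{l=1}^nu_{il}x_l\Big)\,dx .$$

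## 2. An identity from star-shaped distributions

We need the following case of [KTK, Theorem 3.1], which can also be checked in polar coordinates.

**Factorization.** Let $\rho>0$ and $D\ge0$ be continuous on $\mathbb R^p\setminus\{0\}$ and positively homogeneous of degrees $1$ and $a-p$, respectively. Suppose that $x$ has a probability density proportional to $\varphi(\rho(x))D(x)$. Then $\rho(x)$ and $x/\rho(x)$ are independent, and $\rho(x)$ has density proportional to $\varphi(t)t^{a-1}$.

Let $\ell_1,\dots,\ell_L$ be nonzero complex-linear forms spanning $(\mathbb C^n)^*$. Call $I\subset\{1,\dots,L\}$ a *basis* if $(\ell_i)_{i\in I}$ is a basis of $(\mathbb C^n)^*$. Fix radii $r_1,\dots,r_L>0$. For each basis $I$, define a random point $z_I\in\mathbb C^n$ by
$$\ell_i(z_I)=r_i\zeta_i\qquad(i\in I),$$
where the $\zeta_i$ are independent and uniform on the unit circle. Put
$$p_I(r)=\mathbb P\big(|\ell_j(z_I)|\le r_j\text{ for all }j\big).$$

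**Lemma 6.** If the functions $|\ell_i|/r_i$ are pairwise distinct, then $\sum_Ip_I(r)=1$, where the sum is over all bases.

For the forms $z_1,z_2,z_1+z_2$, this says that the angles of a triangle with sides $r_1,r_2,r_3$ add up to $\pi$.

**Proof.** Rescale the forms so that all $r_i=1$. Fix a basis $I_0$ and an integer $q\ge1$. For $0\le s\le1$ set
$$g=\sum_{j\notin I_0}|\ell_j|^{2q},\qquad f=f_s=\sum_{i\in I_0}|\ell_i|^{2q}+sg .$$
Write $\partial_a=\partial/\partial z_a$ and $\bar\partial_b=\partial/\partial\bar z_b$. The matrix $H_{ab}=\partial_a\bar\partial_bf$ is positive semidefinite. Define
$$J(s)=\int_{\mathbb C^n}e^{-f}\det H\,dz,$$
where $dz$ is Lebesgue measure. The function $f$ is a polynomial, and $f\ge c|z|^{2q}$ uniformly in $s$. This justifies the differentiations and integrations by parts below.

*Step 1: $J$ is constant.* Let $C^{ab}$ be the cofactor of $H_{ab}$. We have
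$$\sum_aC^{ab}H_{ac}=\delta_{bc}\det H,\qquad\sum_a\partial_aC^{ab}=0,\qquad\sum_b\bar\partial_bC^{ab}=0 .$$
The last two are the usual divergence identities for the cofactors of a Jacobian matrix.

Since $f$ has bidegree $(q,q)$, Euler's identity gives $\sum_cH_{ac}\bar z_c=q\,\partial_af$ and $\sum_b\bar z_b\bar\partial_bf=qf$. Hence
$$\sum_{a,b}C^{ab}\,\partial_af\,\bar\partial_bf=f\det H,\qquad\sum_{a,b}C^{ab}H_{ab}=n\det H .$$
Integrating by parts twice, we obtain
$$\begin{aligned}
J'(s)&=\int e^{-f}\Big(-g\det H+\sum_{a,b}C^{ab}\partial_a\bar\partial_bg\Big)dz\\
&=\int g\Big(-e^{-f}\det H+\sum_{a,b}C^{ab}\partial_a\bar\partial_be^{-f}\Big)dz\\
&=\int g\,(f-n-1)\,e^{-f}\det H\,dz .
\end{aligned}$$

Apply the factorization to the probability density $e^{-f}\det H/J(s)$, with $\rho=f^{1/(2q)}$, $D=\det H$, $p=2n$ and $a=2qn$. It shows that $f$ has the Gamma distribution with shape $n$ and scale $1$. It also shows that $f$ is independent of $g/f$, which is homogeneous of degree zero. Since $\mathbb Ef=n$ and $\mathbb Ef^2=n(n+1)$,
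$$\frac{J'(s)}{J(s)}=\mathbb E[g/f]\;\mathbb E\big[f^2-(n+1)f\big]=0 .$$

*Step 2: the endpoints.* At $s=1$ the Cauchy–Binet formula gives
$$\det H=\sum_I|\det\ell_I|^2\prod_{i\in I}q^2|\ell_i|^{2q-2},$$
where $\ell_I$ is the coefficient matrix of $(\ell_i)_{i\in I}$. In the term indexed by $I$, substitute $w_i=\ell_i(z)$ for $i\in I$. The real Jacobian is $|\det\ell_I|^2$.

The measure $q^2|w|^{2q-2}e^{-|w|^{2q}}dw$ on $\mathbb C$ is $\pi q$ times the law of $T^{1/(2q)}\zeta$. Here $T$ is standard exponential, and $\zeta$ is independent of $T$ and uniform on the circle. Therefore
$$J(1)=(\pi q)^n\sum_I\mathbb E\exp\Big(-\sum_{j\notin I}|\ell_j(z_{I,q})|^{2q}\Big),$$
where $\ell_i(z_{I,q})=T_i^{1/(2q)}\zeta_i$ for $i\in I$, with all $T_i,\zeta_i$ independent. The same substitution gives $J(0)=(\pi q)^n$. By Step 1,
$$\sum_I\mathbb E\exp\Big(-\sum_{j\notin I}|\ell_j(z_{I,q})|^{2q}\Big)=1.\tag{1}$$

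*Step 3: $q\to\infty$.* Almost surely $z_{I,q}\to z_I$. For $j\notin I$ write $\ell_j=\sum_{i\in I}c_i\ell_i$. If exactly one $c_i$ is nonzero, then $|c_i|\ne1$ by hypothesis. Otherwise $|\sum c_i\zeta_i|^2$ is a nonconstant trigonometric polynomial. In both cases $|\ell_j(z_I)|\ne1$ almost surely. By bounded convergence, the term of (1) indexed by $I$ tends to $p_I$. ∎

## 3. Proof of Theorem 5

Put $d=k-2$. We use Archimedes' theorem in the following form. If $(x,w)$ is uniform on $S^{k-1}\subset\mathbb R^d\times\mathbb C$, then $x$ is uniform in $B^d$. Given $x$, the point $w$ is uniform on the circle of radius $\sqrt{1-|x|^2}$.

**Finitely many constraints.** Let $u_1,\dots,u_L$ be nonzero vectors spanning $\mathbb R^n$, and put
$$\mathcal P_l=\{A\in\mathbb R^{n\times l}:|A^Tu_i|\le1\text{ for all }i\}.$$
Deleting repetitions, we may assume $u_i\ne\pm u_j$ for $i\ne j$.

For each basis $I$, let $\nu_I$ be the law of the $n\times k$ matrix $A$ for which the vectors $A^Tu_i$, $i\in I$, are independent and uniform on $S^{k-1}$. Let $u_I$ be the square matrix with rows $u_i$, $i\in I$. Define
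$$\nu=\sum_I|\det u_I|^{-d}\;\nu_I|_{\mathcal P_k},$$
where the restrictions are not renormalized. Each summand is invariant under $A\mapsto AQ$ for $Q\in O(k)$.

Write $A=(X,y,y')$ with $X\in\mathbb R^{n\times d}$. Put $z=y+\sqrt{-1}\,y'$ and $\ell_i(z)=\sum_lu_{il}z_l$. Then $A\in\mathcal P_k$ if and only if
$$X\in\mathcal P_d\quad\text{and}\quad|\ell_i(z)|\le r_i(X):=\sqrt{1-|X^Tu_i|^2}\ \text{ for all }i.$$

Under $\nu_I$, the rows of $u_IX$ are independent and uniform in $B^d$. So $X$ has constant density $|\det u_I|^d\operatorname{vol}(B^d)^{-n}$ on a set containing $\mathcal P_d$. Given $X$, the numbers $\ell_i(z)$, $i\in I$, are independent and uniform on the circles of radii $r_i(X)$. Hence the $X$-marginal of $\nu$ has density
$$\operatorname{vol}(B^d)^{-n}\sum_Ip_I(r(X))$$
in the interior of $\mathcal P_d$, and it has no mass elsewhere.

Lemma 6 applies at every interior point $X$. Indeed, all $r_i(X)$ are positive. If $u_j=cu_i$ with $j\ne i$, then $r_j(X)^2-c^2r_i(X)^2=1-c^2\ne0$. So the density is the positive constant $\operatorname{vol}(B^d)^{-n}$. After normalization, $\nu$ is an invariant probability measure on $\mathcal P_k$ whose $X$-marginal is uniform on $\mathcal P_d$.

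**General bodies.** Take a dense sequence $u_1,u_2,\dots$ in $K^\circ\setminus\{0\}$ and apply the construction to its first $L$ terms. For large $L$ the sets $\mathcal P_l$ are compact, and they decrease to $\mathcal O_l(K)$.

A subsequence of the probability measures converges weakly. The limit is invariant and supported on $\mathcal O_k(K)$. Since $\mathcal O_d(K)$ has positive volume, the uniform measures on $\mathcal P_d$ converge to the uniform measure on $\mathcal O_d(K)$. This identifies the marginal of the limit. ∎

## 4. The lower tail in a fixed direction

Let $s_k(\beta)$ be the normalized measure of a cap of angular radius $\beta$ in $S^{k-1}$.

**Proposition 7.** Let $k\ge3$ and let $K_1,\dots,K_m\subset\mathbb R^n$ be bodies. Put $\kappa=2$ if all of them are origin-symmetric, and $\kappa=1$ otherwise. After replacing each $K_j$ by a suitable positive dilate, there is a random $A\in\mathcal O_k(\bigcap_jK_j)$ such that
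$$\mathbb P\big(\|A\theta\|_{K_j}\le\cos\beta\big)\le\big(1-\kappa s_k(\beta)\big)^{n/m}$$
for all $j$, all $\theta\in S^{k-1}$ and all $\beta\in(0,\pi/2)$.

**Proof.** Put $d=k-2$ and
$$F(t)=\operatorname{vol}\mathcal O_d\Big(\bigcap_jt_jK_j\Big),\qquad t\in(0,\infty)^m.$$
This function is positive, nondecreasing in each variable, and homogeneous of degree $nd$. It is therefore continuous. Also $F(t)\le C'(\min_jt_j)^{nd}$, where $C'$ depends on the bodies. So $F$ attains a maximum on $\{\prod_jt_j=1\}$.

Dilate the bodies so that this maximum is at $(1,\dots,1)$. By homogeneity,
$$F(t)\le F(1,\dots,1)\prod_jt_j^{nd/m}\qquad\text{for all }t.\tag{2}$$

Put $K=\bigcap_jK_j$ and take $A$ from Theorem 5. By invariance we may assume $\theta=e_1$. Then $A\theta=Xe_1$, with $X$ uniform in $\mathcal O_d(K)$. Define
$$M=\begin{cases}\{y\in B^d:y_1\le\cos\beta\}&\text{if }\kappa=1,\\ \{y\in B^d:|y_1|\le\cos\beta\}&\text{if }\kappa=2.\end{cases}$$
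By Archimedes' theorem, $M$ has the same volume as $\tau B^d$, where $\tau^d=1-\kappa s_k(\beta)$.

The set $\mathcal E=\{X\in\mathcal O_d(K):\|Xe_1\|_{K_j}\le\cos\beta\}$ is described by the constraints
$$X^Tu\in M\quad(u\in K_j^\circ),\qquad X^Tu\in B^d\quad(u\in K_i^\circ,\ i\ne j).$$
If $x_1,\dots,x_n$ are the rows of $X$, then $X^Tu=\sum_lu_lx_l$. So the rearrangement inequality applies to any finite subfamily of these constraints. It shows that replacing $M$ by $\tau B^d$ does not decrease the volume of the set that the subfamily defines.

Let the subfamilies increase to countable dense subsets of the polars. In the limit,
$$\operatorname{vol}\mathcal E\le F(1,\dots,1,\tau,1,\dots,1),$$
with $\tau$ in position $j$. By (2), the probability of $\mathcal E$ is at most $\tau^{nd/m}=(1-\kappa s_k(\beta))^{n/m}$. ∎

## 5. Proofs of Theorems 1 and 3

### Three elementary facts

**Caps.** For $k\ge3$ and $0<t\le1$,
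$$\frac{\sin^{k-1}\alpha}{k-1}\le2s_k(\alpha)\le\sin^{k-1}\alpha,\qquad s_k(t\alpha)\ge t^{k-1}s_k(\alpha).\tag{3}$$
To see this, write
$$2s_k(\alpha)=\frac{\int_0^\alpha\sin^{k-2}\phi\,d\phi}{\int_0^{\pi/2}\sin^{k-2}\phi\,d\phi}.$$
For the first inequality, insert a factor $\cos\phi$ in the numerator and bound the denominator by $1$. For the second, substitute $\sin\phi=v\sin\alpha$ in the numerator and use $1-v^2\sin^2\alpha\ge1-v^2$. The third follows from $\sin(t\phi)\ge t\sin\phi$.

**Nets.** For $0<\delta\le\pi/4$, the sphere $S^{l-1}$ has a $\delta$-net in the angular metric with at most $(1+\pi/\delta)^l\le(4/\delta)^l$ points. Indeed, the open Euclidean balls of radius $\delta/\pi$ around a maximal $\delta$-separated set are disjoint and lie in $(1+\delta/\pi)B^l$.

**Passing from a net to the sphere.** Let $A\in\mathcal O_l(K)$ and $0<\delta<\alpha$. Then
$$\|A\theta\|_K>\cos(\alpha-\delta)\text{ on a }\delta\text{-net}\quad\Longrightarrow\quad\|A\theta\|_K>\cos\alpha\text{ on }S^{l-1}.\tag{4}$$
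Suppose instead that $\|A\theta_0\|_K\le\cos\alpha$. Choose a net point $\theta$ at angle $\phi\le\delta$ from $\theta_0$. For $u\in K^\circ$, the vector $a=A^Tu$ lies in $B^l$ and satisfies $\langle a,\theta_0\rangle=\cos\gamma$ for some $\gamma\in[\alpha,\pi]$. Thus
$$\langle a,\theta\rangle\le\cos\gamma\cos\phi+\sin\gamma\sin\phi=\cos(\gamma-\phi)\le\cos(\alpha-\delta).$$
Maximizing over $u$ gives a contradiction.

### The embedding criterion

**Proposition 8.** In the setting of Proposition 7, suppose that
$$n\ge\frac{e\,m\,\big(\log m+k\log(4k/\alpha)\big)}{\kappa\,s_k(\alpha)}.$$
Then, for the dilated bodies, there is a linear map $A:\mathbb R^k\to\mathbb R^n$ such that
$$\cos\alpha\le\|A\theta\|_{K_j}\le1\qquad(\theta\in S^{k-1},\ 1\le j\le m).$$
In particular, $A$ is injective.

**Proof.** Take $\delta=\alpha/k$ and $\beta=\alpha-\delta$. By (3),
$$s_k(\beta)\ge(1-1/k)^{k-1}s_k(\alpha)>s_k(\alpha)/e.$$
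Fix a $\delta$-net with at most $(4k/\alpha)^k$ points, and take $A$ from Proposition 7. The probability that $\|A\theta\|_{K_j}\le\cos\beta$ for some $j$ and some net point $\theta$ is at most
$$m\,(4k/\alpha)^k\exp\big(-\kappa ns_k(\beta)/m\big)<1 .$$
Choose $A$ outside this event and apply (4). ∎

### Proof of Theorem 1

Apply Proposition 8 to the unit ball of the space, with $m=1$ and $\kappa=2$. By (3), $1/(2s_k(\alpha))\le(k-1)\lambda^{(k-1)/2}$. Also $1/\alpha\le\sqrt\lambda\le\lambda$. Therefore
$$N(k,\varepsilon)\le\Big\lceil e\,k(k-1)\log(4k\lambda)\,\lambda^{(k-1)/2}\Big\rceil\le3k^2\log(4k\lambda)\,\lambda^{(k-1)/2}.$$

For the lower bound, suppose that $\cos\alpha\le\|A\theta\|_\infty\le1$ on $S^{k-1}$. The rows $a_i$ of $A$ have length at most one. So the caps of radius $\alpha$ around the points $\pm a_i/|a_i|$, for $a_i\neq0$, cover the sphere. Hence $2ns_k(\alpha)\ge1$, and (3) gives $n\ge\lambda^{(k-1)/2}$. ∎

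### Proof of Theorem 3

Add the body $K_{m+1}=B^n$. Apply Proposition 8 to these $m+1$ bodies, with $\varepsilon/3$ in place of $\varepsilon$. The corresponding value of $\lambda$ is at most $3/\varepsilon$. By (3), it suffices that
$$n\ge2ek(m+1)\big(\log(m+1)+k\log(12k/\varepsilon)\big)(3/\varepsilon)^{(k-1)/2}.$$
This follows from the hypothesis when $C$ is a large enough absolute constant.

On $E=A(\mathbb R^k)$, each ratio $\|x\|_{K_j}/|x|$ varies by a factor of at most $(1+\varepsilon/3)^2\le1+\varepsilon$. Undoing the dilations does not change this factor. This proves the first assertion.

For the converse, take $\|x\|_{K_j}=\max_{1\le i\le n}5^{ij}|x_i|$. Suppose that $E$ satisfies the conclusion. Let $A:\mathbb R^k\to E$ be a Euclidean isometry, with rows $a_i$. Put
$$R_j=\max_i5^{ij}|a_i|,\qquad I_j=\{i:5^{ij}|a_i|\ge R_j/2\}.$$
The maximum of $\|A\theta\|_{K_j}$ on the sphere is $R_j$, so its minimum is at least $R_j\cos\alpha>R_j/2$. The covering argument above therefore uses only rows in $I_j$, and it gives $|I_j|\ge\lambda^{(k-1)/2}$.

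Let $j<j'$, $i\in I_j$ and $i'\in I_{j'}$. Then
$$5^{ij}|a_i|\ge\tfrac12\,5^{i'j}|a_{i'}|,\qquad5^{i'j'}|a_{i'}|\ge\tfrac12\,5^{ij'}|a_i|.$$
Multiplying gives $5^{(i'-i)(j'-j)}\ge1/4$, so $i'\ge i$. Thus $\max I_j\le\min I_{j+1}$, and
$$n\ge1+\sum_j(|I_j|-1)\ge m\big(\lambda^{(k-1)/2}-1\big).$$
Since $\lambda\ge9/5$ and $\lambda\ge1/(2\varepsilon)$, the right side is at least $\frac49m(2\varepsilon)^{-(k-1)/2}$. ∎

**Remark.** Let $K$ be the cube. A uniform point of $\mathcal O_k(K)$ has independent rows, uniform in $B^k$. For that model,
$$\mathbb P(\|A\theta\|_\infty\ge\cos\alpha)\le2ns_{k+2}(\alpha)\le n\lambda^{-(k+1)/2}.$$
So it needs $n$ of order $\varepsilon^{-(k+1)/2}$ to reach $\cos\alpha$ with constant probability, even in one direction.

The matrix of Theorem 5 instead has independent rows, uniform on $S^{k-1}$, and Proposition 7 with $m=1$ is an equality. The logarithm in Theorem 1 is the usual cost of covering a sphere by independent random caps.

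## 6. Proof of Theorem 4

If $v$ is uniform on the unit sphere of $\mathbb C^l$ and $0<\phi<\pi/2$, then
$$\mathbb P(|v_1|\ge\cos\phi)=\sin^{2l-2}\phi.\tag{5}$$
For complex $\ell_\infty^n$, the covering argument therefore gives $n\sin^{2k-2}\alpha\ge1$. This is the lower bound.

For the upper bound, let $U\subset\mathbb C^n$ be the dual unit ball under the bilinear pairing, and put $d=k-1$. Let
$$\mathcal O_l=\{A\in\mathbb C^{n\times l}:|A^Tu|\le1\text{ for all }u\in U\}.$$

**Lifting.** There is a random $A\in\mathcal O_k$, invariant under right multiplication by unitary matrices, whose first $d$ columns form a uniform point $X$ of $\mathcal O_d$. The proof is that of Section 3, with Archimedes' theorem applied to the sphere of $\mathbb C^d\times\mathbb C$ and with three changes:

- $z$ is the last column of $A$;
- repetitions are deleted up to scalars of modulus one;
- the weight of a basis is $|\det u_I|^{-2d}$, the reciprocal of the real Jacobian of $X\mapsto u_IX$.

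Lemma 6 was proved for complex coefficients, so it applies unchanged.

**The lower tail.** We use the Brunn–Minkowski inequality in place of rearrangement. For a body $M\subset\mathbb C^d$ put
$$G(M)=\operatorname{vol}\{X\in\mathbb C^{n\times d}:X^TU\subset M\}^{1/(2nd)}.$$
The functional $G$ is monotone, homogeneous of degree one, and unitarily invariant. By Brunn–Minkowski, $G(M+M')\ge G(M)+G(M')$.

Let $B$ be the unit ball of $\mathbb C^d$, and let $w$ be the mean of the support function $h_M$ over the unit sphere. The unitary group is transitive on that sphere. So $wB$ is a Hausdorff limit of finite Minkowski averages of unitary images of $M$. It follows that $G(M)\le wG(B)$.

Take $M=\{y\in B:|y_1|\le\cos\beta\}$, where $0<\beta<\pi/2$. If $v$ is a unit vector with $|v_1|\ge\cos(\beta/2)$, the computation used for (4) gives $h_M(v)\le\cos(\beta/2)$. Elsewhere on the sphere $h_M\le1$. By (5),
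$$1-w\ge\big(1-\cos(\beta/2)\big)\sin^{2d-2}(\beta/2)\ge\tfrac12\sin^{2d}(\beta/2).$$
Consequently, for each unit vector $\theta\in\mathbb C^k$,
$$\mathbb P(\|A\theta\|\le\cos\beta)=\Big(\frac{G(M)}{G(B)}\Big)^{2nd}\le\exp\big(-nd\sin^{2d}(\beta/2)\big).$$

**Conclusion.** Take $\beta=\delta=\alpha/2$ and a $\delta$-net of $S^{2k-1}$ with at most $(8/\alpha)^{2k}$ points. By the union bound and (4), the required embedding exists whenever
$$nd\sin^{2d}(\alpha/4)>2k\log(8/\alpha).$$
We have $\sin(\alpha/4)\ge\frac14\sin\alpha$, $2k/d\le4$ and $1/\alpha\le\lambda$. So it suffices that $n>4\log(8\lambda)(16\lambda)^{k-1}$, which gives the stated bound. ∎
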